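\documentclass{elsarticle}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\vec#1{\boldsymbol{#1}}
\def\bu{\vec{u}}\def\bw{\vec{w}}\def\bU{\vec{U}}\def\bV{\vec{V}}\def\bR{\vec{R}}
\def\bS{\mathbb{S}}\def\bA{\mathbb{A}}\def\bB{\mathbb{B}}\def\bI{\mathbb{I}}
\def\vr{\varrho}\def\vt{\vartheta}\def\ep{\varepsilon}
\def\cE{\mathcal{E}}\def\cG{\mathcal{G}}\def\cK{\mathcal{K}}\def\cD{\mathcal{D}}
\def\one{\mathbf{1}}\def\dd{\,\mathrm{d}}
\def\av#1{\langle #1\rangle}
\def\fl#1{[\![#1]\!]}
\DeclareMathOperator{\diver}{div}

\begin{document}
\begin{frontmatter}
\title{On the entropy equality for three-dimensional flows of compressible heat-conducting fluids}
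\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the large-data theory of the compressible Navier--Stokes--Fourier system, the balance of entropy is replaced by an inequality, and the entropy production contains an unidentified measure. We prove that this measure is absent wherever there is fluid. For three-dimensional periodic flows of a Newtonian gas with radiation, temperature-dependent coefficients and adiabatic exponent $\gamma>3$, we construct global weak solutions for arbitrary data of finite energy and entropy. Their balances of entropy and of total energy are equalities outside the vacuum. No upper bound on the density, the velocity or the temperature is assumed. The main tool is a theorem on the defect in the balance of mechanical energy, valid for any square integrable stress. Defects inside the vacuum are not excluded.
\end{abstract}
\end{frontmatter}

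\section{Introduction}

A Navier--Stokes--Fourier fluid produces entropy by friction and by heat conduction, and both contributions are given by explicit formulas. The theory of global weak solutions retains only half of this statement. Feireisl \cite{Fe} works with an inequality for the thermal energy. Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} and Feireisl and Novotn\'y \cite{FN} allow the entropy production to be any measure that dominates the classical expression. The inequality is also what is obtained in the recent work \cite{FLSY} for limits of uniformly bounded numerical solutions. To our knowledge, it has remained open whether the additional production can be removed.

For incompressible fluids, weak solutions with a local balance of total energy and an inequality for the temperature were constructed in \cite{BFM}. The entropy \emph{equality} was proved by Abbatiello, Bul\'i\v{c}ek and Kaplick\'y \cite{ABK} for power-law index at least $11/5$; see \cite{BKW} for planar flows. In those two papers the velocity is an admissible test function in the momentum equation. Here we treat \emph{compressible Newtonian} flows in three dimensions, where neither the convective term nor the pressure is known to be square integrable.

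\medskip

Let $\Omega:=\mathbb{R}^3/\mathbb{Z}^3$, $T\in(0,\infty)$ and $Q_T:=(0,T)\times\Omega$. We seek a density $\vr$, a velocity $\bu$ and a temperature $\vt$, with initial values $(\vr_0,\bu_0,\vt_0)$, such that
\begin{align}
\partial_t\vr+\diver(\vr\bu)&=0,\label{mass}\\
\partial_t(\vr\bu)+\diver(\vr\bu\otimes\bu)+\nabla p&=\diver\bS,\label{mom}\\
\partial_tE+\diver\big((E+p)\bu-\bS\bu-\kappa(\vt)\nabla\vt\big)&=0.\label{energy}
\end{align}
The pressure, the total energy, the entropy and the viscous stress are
\begin{gather*}
p=\vr^\gamma+\vr\vt+\tfrac a3\vt^4,\qquad
E=\tfrac12\vr|\bu|^2+\tfrac{\vr^\gamma}{\gamma-1}+c_v\vr\vt+a\vt^4,\\
\Sigma=c_v\vr\ln\vt-\vr\ln\vr+\tfrac{4a}3\vt^3,\\
\bS=\mu(\vt)\big(\nabla\bu+(\nabla\bu)^T-\tfrac23\diver\bu\,\bI\big)+\zeta(\vt)\diver\bu\,\bI.
\end{gather*}
Here $a,c_v>0$, the functions $\mu,\zeta,\kappa$ are smooth on $[0,\infty)$, and for some $c,C>0$
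\begin{equation}\label{hyp}
\gamma>3,\quad \alpha>\tfrac{16}3,\quad c\le\mu\le C,\quad 0\le\zeta\le C,\quad c\le\frac{\kappa(\vt)}{1+\vt^\alpha}\le C.
\end{equation}
We study the \emph{entropy defect}
\begin{equation}\label{nu}
\nu:=\partial_t\Sigma+\diver(\Sigma\bu-\kappa\nabla\ln\vt)-\frac{\bS:\nabla\bu}{\vt}-\kappa|\nabla\ln\vt|^2.
\end{equation}
It vanishes for smooth solutions, whereas the existing theory gives only $\nu\ge0$. In short, we prove the following.

\begin{thm*}
For all data of finite energy and entropy there is a global weak solution of \eqref{mass}--\eqref{mom} that conserves the total energy and satisfies \eqref{energy} and $\nu=0$ outside the vacuum.
\end{thm*}

\noindent The exact statement is Theorem~\ref{main}. Since $\nu$ may be a singular measure, the words ``outside the vacuum'' need a definition finer than ``almost everywhere''; it is given in \eqref{vac}.

We do not prove that the balance of mechanical energy is an equality. It may contain a defect $\cD\ge0$ of the type considered by Duchon and Robert \cite{DR}. We show instead that $\cD$ produces no entropy in the fluid. The guiding principle comes from equations with measure data \cite{DMOP}: a source concentrated on a set of zero capacity is not seen by bounded functions of the solution. The corresponding property of $\cD$ is our second result, Theorem~\ref{mech}. To prove it we couple the mechanical and the thermal balance through a cut-off function that minimizes, at each time, a functional resembling that of Ambrosio and Tortorelli \cite{AT}. By minimality, the cut-off never has to be differentiated in time.

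The rest of this section fixes notation, recalls two tools and states the results. Theorem~\ref{mech} is proved in Section~\ref{S2} and Theorem~\ref{main} in Section~\ref{S3}. Section~\ref{S4} gives consequences and says what remains open.

\subsection{Basic notation}

Functions on $\Omega$ are identified with periodic functions on $\mathbb{R}^3$. The norms of $L^q(\Omega)$, $W^{1,2}(\Omega)$ and $L^2(Q_T)$ are $\|\cdot\|_q$, $\|\cdot\|_{1,2}$ and $\|\cdot\|$. We abbreviate $L^q(0,T;X(\Omega))$ to $L^qX$. We set
\[
\pi:=\vr^\gamma,\qquad E_{\rm m}:=\tfrac12\vr|\bu|^2+\tfrac{\pi}{\gamma-1},\qquad\lambda:=\tfrac13-\tfrac1\gamma>0,
\]
$d_\xi f:=f(\cdot+\xi)-f$ and $\cK f:=\nabla\Delta^{-1}(f-\int_\Omega f)$. We often use Poincar\'e's inequality in the form
\begin{equation}\label{poin}
\|f\|_{1,2}\le C\Big(\|\nabla f\|_2+\int_\Omega g|f|\Big),
\end{equation}
where $g\ge0$ and $C$ depends on an upper bound for $\|g\|_2$ and a positive lower bound for $\int_\Omega g$.

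\subsection{Mathematical tools}

\begin{prop}[Renormalization, see \cite{DL}, {\cite[Ch.~6]{NS}}]\label{ren}
Let $0\le\vr\in L^\infty L^\gamma$, $\gamma>3$, and $\bu\in L^2W^{1,2}$ solve \eqref{mass}. Then $\vr\in\mathcal{C}([0,T];L^q(\Omega))$ for $q<\gamma$, and
\[
\partial_tb(\vr)+\diver(b(\vr)\bu)=(b(\vr)-\vr b'(\vr))\diver\bu
\]
for $b(z)=z\ln z$ and for every Lipschitz, piecewise $\mathcal{C}^1$ function $b$.
\end{prop}

\begin{prop}[Commutator estimate, see \cite{CM}, {\cite[Ch.~5]{Li}}]\label{comm}
Let $2<n<\infty$ and $\frac1l=\frac12+\frac1n$. Then $\mathcal{C}(\bu,b):=(\bu\cdot\nabla)\cK b-\cK\diver(b\bu)$ satisfies
$\|\mathcal{C}(\bu,b)\|_{W^{1,l}(\Omega)}\le C\|\bu\|_{1,2}\|b\|_n$.
\end{prop}

\subsection{Formulation of the main results}

We always take the representative of $\vr$ that is continuous in time. A finite measure $\mathfrak{m}\ge0$ on $[0,T)\times\Omega$ is \emph{carried by the vacuum} if
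\begin{equation}\label{vac}
\lim_{s\to0+}\int\Theta_s\dd\mathfrak{m}=0,\qquad
\Theta_s(t,x):=\frac{|B_s(x)\cap\{\vr(t)\ge s^\lambda\}|}{|B_s(x)|}.
\end{equation}

Velocities need not be compact in the vacuum, so the flux $\bS\bu$ may acquire a defect there. We describe it as follows. A field $\vec{b}\in\mathcal{C}_c([0,T)\times\Omega)^3$ is \emph{admissible} if, for some $L<\infty$,
\begin{equation}\label{adm}
\int_\Omega|\vec{b}(t)|^2f^2\le\|\nabla f\|_2^2+L\int_\Omega\vr(t)f^2\qquad\text{for all $t$ and all }f\in W^{1,2}(\Omega).
\end{equation}
A finite vector measure $\bR$ is a \emph{vacuum flux} if there is $C_R$ such that $|\int\vec{b}\cdot\mathrm{d}\bR|\le C_R$ for all admissible $\vec{b}$. In that case $|\bR|$ is carried by the vacuum. Indeed, since $\|d_\xi f\|_2\le|\xi|\|\nabla f\|_2$, every field with $2s|\vec{b}(t,x)|\le\fint_{B_s(x)}\min\{1,s^{-\lambda}\vr(t)\}$ is admissible, and so $\int\Theta_s\dd|\bR|\le2C_Rs$.

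Let $h$ be a smooth function on $[0,\infty)$ that is constant for large arguments. Multiplying the equation for the temperature by $h(\vt)$ leads to the quantities
\begin{gather*}
G_h(\vt):=\int_0^\vt4az^3h(z)\dd z,\qquad e_h(\vr,\vt):=c_v\vr\int_1^\vt h(z)\dd z+G_h(\vt),\\
F_h:=\big((\vr\vt+\tfrac{4a}3\vt^4)h(\vt)-G_h(\vt)\big)\diver\bu-h(\vt)\bS:\nabla\bu+h'(\vt)\kappa|\nabla\vt|^2,\\
\nu_h:=\partial_te_h+\diver\big(e_h\bu-h(\vt)\kappa\nabla\vt\big)+F_h.
\end{gather*}
The distribution $\nu_h$ is linear in $h$ and vanishes for smooth solutions. Let $\mathcal{H}$ be the set of those $h$ that are non-negative and non-increasing. In the next definition and in \eqref{nu}, test functions belong to $\mathcal{C}_c^\infty([0,T)\times\Omega)$ and the time derivatives include the initial data.

\begin{defn}\label{def}
A triple $(\vr,\bu,\vt)$ with $\vr\ge0$ and $\vt>0$ a.e. is a \emph{suitable weak solution} if
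\begin{equation}\label{class}
E,\ \vr\ln\vt\in L^\infty L^1,\qquad\bu,\ \ln\vt,\ \vt^{\alpha/2}\in L^2W^{1,2},\qquad\frac{\bS:\nabla\bu}{\vt}\in L^1(Q_T),
\end{equation}
equations \eqref{mass} and \eqref{mom} hold, $\nu_h\ge0$ for all $h\in\mathcal{H}$, and for some vacuum flux $\bR$
\begin{equation}\label{energyR}
\partial_tE+\diver\big((E+p)\bu-\bS\bu-\kappa\nabla\vt+\bR\big)=0.
\end{equation}
\end{defn}

The flux in \eqref{energyR} is integrable by \eqref{cubic}, \eqref{tail} and \eqref{temp} below. In particular, $\int_\Omega E$ is conserved.

\begin{thm}\label{main}
Assume \eqref{hyp}. Let $0\le\vr_0\in L^\gamma(\Omega)$, $\int_\Omega\vr_0>0$, $0<\vt_0\in L^4(\Omega)$ and $\vr_0|\bu_0|^2,\ \vr_0\ln\vt_0\in L^1(\Omega)$.
\begin{itemize}
\item[\rm(a)] There exists a suitable weak solution.
\item[\rm(b)] For every suitable weak solution, $\nu$ is a finite non-negative measure that does not charge $\{0\}\times\Omega$, is singular with respect to the Lebesgue measure, and is carried by the vacuum.
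\end{itemize}
\end{thm}

The second theorem does not involve the temperature or the form of the stress. Let $\vr\ge0$, $\bu$ and a symmetric tensor $\bA$ satisfy \eqref{mass} and
\begin{gather}
\partial_t(\vr\bu)+\diver(\vr\bu\otimes\bu)+\nabla\pi=\diver\bA+\vec{f},\label{momA}\\
\|E_{\rm m}\|_{L^\infty L^1}+\|\bu\|_{L^2W^{1,2}}+\|\bA\|\le M_0.\label{M0}
\end{gather}

\begin{thm}\label{mech}
Let $\gamma>3$, $\int_\Omega\vr>0$, and let \eqref{mass}, \eqref{momA}, \eqref{M0} hold in $Q_T$ with $\vec{f}=\vec{0}$. Let $0\le\mathfrak{m}\le\cD$ be finite measures and $\bR$ a vacuum flux such that, in $Q_T$,
\begin{align}
\partial_tE_{\rm m}+\diver\big((E_{\rm m}+\pi)\bu-\bA\bu+\bR\big)+\bA:\nabla\bu&=-\cD,\label{D}\\
\partial_tZ+\diver\vec{q}&=F-\mathfrak{m},\label{Z}
\end{align}
where $\vec{q}\in L^2(Q_T)^3$, $F\in L^1(Q_T)$ and $1+\vr\le Z\le C_Z(1+\vr)$. Then $\cD$ is singular with respect to the Lebesgue measure and $\mathfrak{m}$ is carried by the vacuum.
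\end{thm}

\section{Proof of Theorem~\ref{mech}}\label{S2}

By \eqref{M0} and H\"older's inequality,
\begin{equation}\label{cubic}
\vr\bu\in L^\infty L^{3/2}\cap L^2L^{\frac{6\gamma}{\gamma+6}}\subset L^2(Q_T),\qquad \vr|\bu|^3\in L^q(Q_T)\ \text{ for some }q>1.
\end{equation}
For the last claim write $\vr|\bu|^3=\vr^z(\vr|\bu|^2)^{1-z}|\bu|^{1+2z}$ with $z$ slightly below $\frac12$.

\subsection{Estimates of the pressure}

In this subsection we use only \eqref{mass}, \eqref{momA} and \eqref{M0}. We allow a force with $\|\vec{f}\|_{L^{1/(1-\sigma)}(Q_T)}\le M_0$ for some $\sigma\in(0,\lambda]$. Constants depend only on $M_0,T,\gamma,\sigma$. For integers $j\ge0$ let
\[
\pi_j:=\min\{(\pi-2^j)_+,2^j\}.
\]
The first estimate applies the pressure test function of Lions \cite{Li} to differences. Two-point estimates of the density were introduced in this subject by Bresch and Jabin \cite{BJ}.

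\begin{prop}\label{P1}
There are $c_j\ge0$ with $\sum_jc_j\le C$ such that, for all $j$ and $\xi\in\mathbb{R}^3$,
\begin{equation}\label{two}
\int_{Q_T}d_\xi\pi\,d_\xi\pi_j\le c_j+C|\xi|2^{j(1-\sigma)}.
\end{equation}
\end{prop}

\begin{proof}
By Proposition~\ref{ren}, $\partial_t\pi_j+\diver(\pi_j\bu)=g\diver\bu$ with $|g|+\pi_j\le C2^j\one_{\{\pi\ge2^j\}}$. Thus $\|g\|_n+\|\pi_j\|_n\le C2^{j(1-1/n)}$ at each time. Put $\vec{\varphi}:=d_{-\xi}d_\xi\cK\pi_j$, so that $\|\vec{\varphi}\|_n\le C|\xi|2^{j(1-1/n)}$ for $1<n<\infty$. We have
\begin{align*}
\partial_t\vec{\varphi}+(\bu\cdot\nabla)\vec{\varphi}
={}&d_{-\xi}d_\xi\big(\cK(g\diver\bu)+\mathcal{C}(\bu,\pi_j)\big)\\
&+\sum_\pm(d_{\pm\xi}\bu\cdot\nabla)\cK\pi_j(\cdot\pm\xi).
\end{align*}
By Proposition~\ref{comm} with $n=1/\lambda$, this is bounded in $L^2L^l$ by $C|\xi|2^{j(1-\lambda)}$, and $l$ is conjugate to $\frac{6\gamma}{\gamma+6}$. Since $\diver\vec{\varphi}$ is bounded, mollification shows that \eqref{momA} can be tested by $\vec{\varphi}$. We estimate the terms at $t=0,T$ with $n=3$ and the force with $n=1/\sigma$. With $A:=\Delta^{-1}\diver\diver\bA\in L^2(Q_T)$, the result is
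\[
\int_{Q_T}d_\xi\pi\,d_\xi\pi_j\le\int_{Q_T}d_\xi A\,d_\xi\pi_j+C|\xi|2^{j(1-\sigma)}.
\]
The part of the last integral where $|d_\xi A|\le\frac12|d_\xi\pi|$ is absorbed on the left. Elsewhere $|d_\xi\pi_j|\le\min\{2^j,2|d_\xi A|\}$. If moreover $|d_\xi A|<2^{j-2}$ and $d_\xi\pi_j\ne0$, then both $(t,x)$ and $(t,x+\xi)$ lie in $S_j:=\{2^{j-1}\le\pi\le2^{j+2}\}$. Hence \eqref{two} holds with
\[
c_j:=C\int_{Q_T}\big(2^j|A|\one_{\{|A|\ge2^{j-3}\}}+|A|^2\one_{S_j}\big),
\]
and $\sum_jc_j\le C\|A\|^2$.
\end{proof}

The next estimate controls the flux of energy due to high pressures.

\begin{prop}\label{P2}
Divide $\Omega$ into cubes $K$ of side $r$. Let $P=2^J$ and $0<m_0\le Pr^3$. Let $\phi_K(t)\in[0,1]$ be measurable, with $m_K:=\phi_K\int_K\pi\one_{\{\pi>P\}}\le m_0$. Then
\[
\int_0^T\sum_K\phi_K^2\|\pi\one_{\{\pi>2P\}}\|^2_{L^{6/5}(K)}\le C\Big(\frac{m_0}P\Big)^{2/3}+\frac{Cm_0}{P^\sigma}+\frac Cr\int_0^T{\sum_K}^*m_K^2,
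\]
where $\sum^*$ runs over the cubes with $|K\cap\{\pi>P\}|>\frac12|K|$. Moreover, for $P\ge C$,
\begin{equation}\label{tail}
\|\pi\one_{\{\pi>2P\}}\|^2_{L^2L^{6/5}}\le CP^{-\sigma},\qquad\|\pi\|_{L^{4/3}(Q_T)}\le C.
\end{equation}
\end{prop}

\begin{proof}
Fix $t$ and $K$, and put $v_j:=|K\cap\{\pi>2^j\}|$. The norm over $K$ is at most $C\sum_{j\ge J}2^jv_{j+1}^{5/6}$. Indices with $v_j>\frac12|K|$ occur only for cubes in $\sum^*$. Summing a geometric series, we see that they contribute at most $Cr^{-1/2}\int_K\pi\one_{\{\pi>P\}}$. This gives the last term.

For the other indices put $\ell_j^3:=2^{-j}m_0$ and $v:=\max\{2v_j,\ell_j^3\}\le|K|$. Every point of $K$ lies in a subcube of volume $v$, and $\pi\le2^j$ on at least half of that subcube. Therefore
\begin{equation}\label{iso}
X_{j,K}:=\int_K\int_K\frac{(\pi(x)-\pi(y))(\pi_j(x)-\pi_j(y))}{(|x-y|+\ell_j)^5}\ge c\,4^jv_{j+1}v^{-2/3}.
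\end{equation}
As $\phi_Kv\le2\ell_j^3$, we obtain $\phi_K^24^jv_{j+1}^{5/3}\le C\ell_j^4X_{j,K}$. By \eqref{two},
\[
\ell_j^4\int_0^T\sum_KX_{j,K}\le C\ell_j^2+C\ell_j^32^{j(1-\sigma)}=C(2^{-j}m_0)^{2/3}+Cm_02^{-j\sigma}.
\]
Minkowski's inequality in $j$ gives the first assertion.

For \eqref{tail} take $r=1$, $\phi_K=1$ and $m_0=\gamma M_0$; the sum $\sum^*$ is then empty for $P\ge2m_0$. In this case \eqref{iso} also yields $\int_0^Tv_{j+1}\le C2^{-j(4/3+\sigma)}$, which gives the bound in $L^{4/3}$.
\end{proof}

Low pressures behave almost like a square integrable stress.

\begin{prop}\label{P3}
Let $\sigma=\lambda$, $P=2^J$ and $\pi^\flat:=\min\{\pi,2P\}$. There is a bounded function $\varpi$, independent of $J$, with $\varpi(\xi)\to0$ as $\xi\to0$, such that
\begin{equation}\label{low1}
\|d_\xi\pi^\flat\|^2\le\varpi(\xi)+C|\xi|P^{1-\lambda}.
\end{equation}
Moreover, for all $\vec{\varphi}\in L^2W^{1,2}$,
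\begin{equation}\label{low2}
\Big|\int_{Q_T}\pi^\flat\diver\vec{\varphi}\Big|\le C\|\nabla\vec{\varphi}\|+CP^{5/6}\|\sqrt\vr\,\vec{\varphi}\|.
\end{equation}
\end{prop}

\begin{proof}
For $i\le J$ we have $\pi^\flat=\min\{\pi,2^i\}+\sum_{j=i}^J\pi_j$. The sum is a non-decreasing $1$-Lipschitz function of $\pi$. So \eqref{two} gives \eqref{low1} with
\[
\varpi(\xi):=2\inf_i\Big(\|d_\xi\min\{\pi,2^i\}\|^2+\sum_{j\ge i}c_j\Big),
\]
the case $i>J$ being trivial.

For \eqref{low2} let $\ell_j:=2^{-j(1-\lambda/2)}$. For $|\xi|\le\ell_j$ the right-hand side of \eqref{two} is at most $\tilde c_j:=c_j+C2^{-j\lambda/2}$, which is summable. Add and subtract the mollification of $\pi_j$ at scale $\ell_j$, and integrate by parts in the mollified term. This gives
\[
\Big|\int_{Q_T}\pi_j\diver\vec{\varphi}\Big|\le C\fint_{|\xi|<\ell_j}\int_{Q_T}|d_\xi\pi_j|\big(|\nabla\vec{\varphi}|+\ell_j^{-1}|\vec{\varphi}|\big).
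\]
Let $M$ be the maximal function of $|\nabla\vec{\varphi}|$ in $x$. If $d_\xi\pi_j(x)\ne0$, then $\vr\ge2^{j/\gamma}$ at $x$ or at $x+\xi$. Hence
\[
\ell_j^{-1}|\vec{\varphi}(x)|\le C\sum_{y\in\{x,x+\xi\}}\big(2^{5j/6}\sqrt{\vr(y)}\,|\vec{\varphi}(y)|+M(y)\big).
\]
Since $\|d_\xi\pi_j\|\le C$, the terms containing $\sqrt\vr$ add up to the last term of \eqref{low2}.

The other terms are bounded by $C\int_{Q_T}M\sum_jg_j$, where $g_j:=\fint_{|\xi|<\ell_j}|d_\xi\pi_j|\le2^j$. It remains to bound $\|\sum_jg_j\|$. We have $\|g_j\|^2\le\tilde c_j$ and the sets $S_j$ have bounded overlap, so $\|\sum_jg_j\one_{S_j}\|\le C$. Outside $S_j$, $d_\xi\pi_j\ne0$ implies $|d_\xi\pi|\ge2^{j-1}$. Thus $\tilde g_j:=g_j(1-\one_{S_j})$ satisfies $\int_{Q_T}\tilde g_j\le2^{1-j}\tilde c_j$. Finally, $(\sum_j\tilde g_j)^2\le4\sum_j2^j\tilde g_j$.
\end{proof}

\subsection{A minimization problem}

From now on the hypotheses of Theorem~\ref{mech} hold and $\sigma=\lambda$. Fix $\omega,\delta\in(0,1)$ and a smooth field $\bV_0$ with $\|\bu-\bV_0\|_{L^2W^{1,2}}\le\delta$. For large integers $J$ put
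\[
P:=2^J,\quad\ep:=P^{-1},\quad r:=\lceil P^{1-\lambda/4}\rceil^{-1},\quad\tau:=\ep^{5/3},\quad s:=c_*\sqrt\ep,
\]
where $c_*=c_*(\omega,C_Z)>0$ is chosen in Step~2a. Constants $C$ may depend on $\omega$ and on the solution, but not on $J$ or $\delta$. Limits and the symbol $o$ refer to $J\to\infty$. Since $2-3/\gamma=1+3\lambda$,
\begin{equation}\label{scales}
\ep/r\le C\ep^{\lambda/4},\quad r=o(s),\quad rP^{1-\lambda}\to0,\quad r^{2-3/\gamma}=o(\ep^{1+\lambda}),\quad r^2P^{1/\gamma}=o(\tau).
\end{equation}

Let $H:=\vr\int_0^\vr(z^\gamma-P)_+z^{-2}\dd z$, $\pi^\sharp:=\pi-\pi^\flat$ and $\bB:=\bA-\pi^\flat\bI$. The ratio $H/P$ is a fixed function of $\pi/P$. It vanishes on $[0,1]$, grows quadratically near $1$ and linearly at infinity. Therefore
\begin{equation}\label{H}
H\le C\pi\one_{\{\pi>P\}},\qquad\pi\one_{\{\pi>2P\}}+\pi_J^2/P\le CH.
\end{equation}
Subtract from \eqref{D} the renormalized equation for the Lipschitz function $\frac\pi{\gamma-1}-H$ of $\vr$, and use \eqref{mass} and \eqref{momA}. For each constant vector $\vec{c}$, the function $e=\frac12\vr|\bu-\vec{c}|^2+H$ then satisfies
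\begin{equation}\label{rel}
\partial_te+\diver\big(e\bu+(\pi^\sharp\bI-\bB)(\bu-\vec{c})+\bR\big)+\bB:\nabla\bu+\pi_J\diver\bu=-\cD.
\end{equation}

Let $\eta(x):=c\exp(-\sqrt{1+|x|^2})$ have integral one, and $\eta_r:=r^{-3}\eta(\cdot/r)$. We write
\[
\av{g}(x):=\int_{\mathbb{R}^3}\eta_r(x-y)g\dd y,\qquad\fl{\vec{g}}(x):=\int_{\mathbb{R}^3}\nabla\eta_r(x-y)\cdot\vec{g}\dd y.
\]
Note that $|\nabla\eta_r|\le\eta_r/r$. Inside these brackets the fields $\bU,\bV,\bw$ introduced below are evaluated at $x$, and all other functions at $y$. Put
\[
\bU(x):=\fint_{B_r(x)}\bu,\qquad\bu':=\bu(y)-\bU(x),\qquad N:=r^{-1}\av{|\bu'|^6}^{1/6}.
\]
For $k\ge1$ the Sobolev--Poincar\'e inequality gives
\begin{equation}\label{SP}
\|\bu-\bU(x)\|_{L^6(B_{kr}(x))}\le Ck^{1/2}\|\nabla\bu\|_{L^2(B_{kr}(x))}.
\end{equation}
Summing over annuli, and using $r|\nabla N|\le C(N+|\nabla\bU|)$ and H\"older's inequality, we get
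\begin{equation}\label{N}
\|N\|+r\|\nabla N\|\le C,\qquad\av{\vr|\bu'|^2}\le\av{\pi}^{1/\gamma}r^2N^2\le Cr^{2-3/\gamma}N^2.
\end{equation}

The presence of fluid is measured by
\[
\beta:=\min\{1,\ep^{-\lambda}\vr\},\qquad\bar\beta:=\eta_s*\beta,\qquad Y:=\bar\beta\av{Z}.
\]
The function $Y$ is bounded in $L^\infty L^3$, and $Y\le Cr^{-3/\gamma}\le\ep/r^2$ for large $J$. On $[0,1]$ define
\[
\Phi(z):=\omega\int_0^z\frac{y\dd y}{z_0-y},
\]
where $z_0>1$ is determined by $\Phi(1)=1$. Then $\Phi,\Phi',\Phi''$ are comparable to $z^2,z,1$, with constants depending on $\omega$, and
\begin{equation}\label{Phi}
\Phi'(z)^2\le\omega z^2\Phi''(z).
\end{equation}

For $\chi\in W^{1,2}(\Omega;[0,1])$ and $\bV\in W^{1,2}(\Omega)^3$ put
\[
\phi:=\Phi(\chi),\qquad e:=\tfrac12\vr|\bu-\bV|^2+H,\qquad\cE:=\av{e},\qquad\bw:=\bU-\bV,
\]
and consider
\[
\mathcal{J}_t(\chi,\bV):=\int_\Omega\big(\phi\,\cE+(1-\phi)^2Y+\ep|\nabla\chi|^2\big)+\tau\|\bV-\bV_0\|_{1,2}^2.
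\]
By the direct method the minimum $\cG(t)$ is attained for a.a. $t$, and $\cG(t)\le\mathcal{J}_t(0,\bV_0)\le C$. From now on $(\chi,\bV)(t)$ is a measurable selection of minimizers.

Extend $\Phi$ to an even $\mathcal{C}^1$ function, affine on $[1,\infty)$. Replacing any $\chi$ by $\min\{|\chi|,1\}$ does not increase the functional. So the minimizer is also an unconstrained one, and
\begin{equation}\label{EL}
2\ep\Delta\chi=\Phi'(\chi)\big(\cE-2(1-\phi)Y\big).
\end{equation}
In particular $\chi(t)\in W^{2,3}(\Omega)$.

\subsection{Estimates of the minimizers and conclusion}

The measure $\cD$ decreases $\cG$ where $\phi$ is not small, and $\mathfrak{m}$ decreases it where $1-\phi$ is not small. We show that all other contributions to the change of $\cG$ are negligible. Fix $\psi\in\mathcal{C}_c^\infty(0,T)$ with $0\le\psi\le1$. The proof consists of the following steps.

\medskip\noindent\textbf{Step 1:} The minimum is small:
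\begin{equation}\label{st1}
\int_0^T\cG=o(\ep),\qquad\|\nabla\chi\|+\|1-\phi\|\to0.
\end{equation}

\noindent\textbf{Step 2a:} For a.a. $t$ and all $f\in W^{1,2}(\Omega)$, the quantity
$\mathcal{Q}(f):=\int_\Omega(\Phi'(\chi)^2\cE+\ep\Phi''(\chi)|\nabla\chi|^2)f^2$ satisfies
\begin{align}
\mathcal{Q}(f)&\le4\omega\ep\int_\Omega\chi^2|\nabla f|^2+C\int_\Omega(1-\phi)\chi^2Yf^2,\label{F1}\\
\mathcal{Q}(f)&\le10\omega\ep\|\nabla f\|_2^2+C\ep^{-\lambda}\int_\Omega\av{\vr}\chi^2f^2.\label{F2}
\end{align}
In addition,
\begin{equation}\label{sup}
\chi^2\av{H}\le C\ep/r^2,\qquad\chi^2\av{\vr}\le\chi^2\av{\pi}^{1/\gamma}\le CP^{1/\gamma}.
\end{equation}

\noindent\textbf{Step 2b:} We have
\begin{gather}
\|\bw\|_{L^2W^{1,2}}+\big\||\bw|\nabla\chi\big\|+\tau^{-1/2}\|\chi\av{\vr}^{1/2}\bw\|\le C\delta+o(1),\label{w}\\
\|\chi\cE^{1/2}(rN+|\bw|)\|^2\le C\ep,\qquad\|\chi\cE\|+\|\chi^2\av{\vr}^{1/2}\cE^{1/2}\bU\|\to0.\label{E}
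\end{gather}

\noindent\textbf{Step 3:} Let $\cD^{a}$ be the density of the absolutely continuous part of $\cD$. For large $J$,
\begin{equation}\label{st3}
\frac12\int_{Q_T}\psi\av{\phi}\cD^a+\frac14\int\psi\av{\bar\beta}\dd\mathfrak{m}\le4\omega C_R+\int_0^T\Big(\psi'\cG+\psi\sum_{i=1}^6I_i\Big),
\end{equation}
where
\begin{gather*}
I_1:=-\int_\Omega\phi\fl{e\bU},\qquad I_2:=-\int_\Omega\phi\fl{\pi^\sharp\bw},\qquad I_3:=\int_\Omega\phi\fl{\bB\bw},\\
I_4:=-\int_\Omega\phi\fl{(e+\pi^\sharp)\bu'},\qquad
I_5:=\int_\Omega\phi\big(\fl{\bB\bu'}-\av{\bB:\nabla\bu}-\av{\pi_J\diver\bu}\big),\\
I_6:=\int_\Omega(1-\phi)^2\big(\bar\beta\av{F}-\bar\beta\diver\av{\vec{q}}+\av{Z}\partial_t\bar\beta\big)-2\tau(\bV-\bV_0,\partial_t\bV_0)_{1,2}.
\end{gather*}

\noindent\textbf{Step 4:} We have $|\int_0^T\psi\sum_iI_i|\le C\delta+o(1)$.

\medskip\noindent\textbf{Step 5:} We let $J\to\infty$, $\delta\to0$ and $\omega\to0$, in this order.

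\begin{proof}[\bf Ad Step 1]
We use the competitor $((1-2z)_+,\bU)$, where $z:=2\av{\pi_{J-1}}/P\in[0,1]$. Put
\[
\Xi(x):=\iint\eta_r(x-y)\eta_r(x-y')(\pi(y)-\pi(y'))(\pi_{J-1}(y)-\pi_{J-1}(y'))\dd y\dd y'.
\]
By \eqref{two} and \eqref{scales}, $\int_{Q_T}\Xi\le c_{J-1}+CrP^{1-\lambda}\to0$. The function $\Xi$ dominates the variance of $\pi_{J-1}$ with respect to the probability $\eta_r(x-y)\dd y$. Hence $|\nabla z|^2\le C(Pr)^{-2}\Xi\le C\Xi$.

If $z(x)<\frac12$, the set $\{\pi\le\frac78P\}$ has probability at least $\frac13$, and so $\av{H}\le C\av{\pi\one_{\{\pi>P\}}}\le C\ep\,\Xi$ at $x$. The kinetic term and the term with $\tau$ contribute $o(\ep)$ by \eqref{N} and \eqref{scales}. By \eqref{tail}, the term with $Y$ contributes at most
\[
C\int_{Q_T}(1+\av{\vr})z\le C\int_{Q_T}\vr\one_{\{\pi>P/2\}}\le CP^{1/\gamma-4/3}=o(\ep).
\]
Thus $\int_0^T\cG=o(\ep)$ and $\|\nabla\chi\|\to0$. Conservation of mass and the bound in $L^\gamma$ give $\int_\Omega\bar\beta\ge\int_\Omega\min\{1,\vr\}\ge c>0$. So \eqref{poin} with $g=\bar\beta\le Y$ yields $\|1-\phi\|\to0$.
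\end{proof}

\begin{proof}[\bf Ad Step 2a]
By truncation we may assume that $f$ is bounded. Test \eqref{EL} by $\Phi'(\chi)f^2$. By \eqref{Phi},
\[
4\Phi'|f||\nabla\chi||\nabla f|\le\Phi''|\nabla\chi|^2f^2+4\omega\chi^2|\nabla f|^2,
\]
and \eqref{F1} follows.

Next, $Y\le C_Z(\bar\beta+\av{\vr})$. Comparing two translates of $g\in W^{1,2}(\Omega)$ and averaging over them with the weights $\eta_s$ and $\eta_r$, we find
\[
\int_\Omega\bar\beta g^2\le2\int_\Omega\av{\beta}g^2+Cs^2\|\nabla g\|_2^2.
\]
Apply this to $g=\chi f$ and use $\beta\le\ep^{-\lambda}\vr$. If $c_*$ is small, the resulting term with $s^2$ in \eqref{F1} is at most $\frac12\mathcal{Q}(f)+\omega\ep\|\nabla f\|_2^2$. This proves \eqref{F2}.

A cut-off function $f$ in \eqref{F1} gives $\int_{B_{2r}(x)}\chi^2\av{H}\le C\ep r$. The values of $\av{H}$ on this ball are mutually comparable. By \eqref{EL}, $\Delta\chi\ge-Cr^{-2}\chi$, so $\chi(x)^2\le C\fint_{B_{2r}(x)}\chi^2$. This proves the first bound in \eqref{sup}. The second follows from $\pi\le CH+2P$ and $\ep/r^2\le P$.
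\end{proof}

\begin{proof}[\bf Ad Step 2b]
By \eqref{N}, \eqref{sup} and \eqref{scales}, $\int_{Q_T}\phi\av{\vr|\bu'|^2}=o(\tau)$. Comparison of $(\chi,\bV)$ with $(\chi,\bU)$ therefore gives
\[
\frac1{2\tau}\int_{Q_T}\phi\av{\vr|\bu-\bV|^2}+\|\bV-\bV_0\|_{L^2W^{1,2}}^2\le\delta^2+o(1).
\]
As $\bw=(\bu-\bV)-\bu'$, this bounds the first and third terms in \eqref{w}. The second term, and the term with $\bw$ in \eqref{E}, are bounded by \eqref{F2} with $f=|\bw|$, because $\tau\le\ep^{1+\lambda}$. For the term with $N$ use \eqref{F1} with $f=rN$, together with \eqref{N} and $Y\le\ep/r^2$.

Since $|\av{\vr(\bu-\bV)}|^2\le2\av{\vr}\cE$, we have $|\nabla\sqrt\cE|^2\le r^{-2}\cE+\av{\vr}|\nabla\bV|^2$. So \eqref{F1} with $f=\sqrt\cE$ and \eqref{sup} give
\[
\|\chi\cE\|^2\le C\frac\ep{r^2}\int_0^T\cG+C\ep P^{1/\gamma}\|\nabla\bV\|^2\to0.
\]

Finally, $|\bU|^2\le2|\bu(y)|^2+2|\bu'|^2$ and H\"older's inequality yield
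\begin{align*}
\bar\beta|\bU|^2&\le2Y^{1/3}\big(\ep^{-\lambda}\eta_s*(\vr|\bu|^3)\big)^{2/3}+2\int\eta_s(x-y)|\bu'|^2\dd y,\\
\bar\beta\av{\vr}|\bU|^2&\le2Y^{1/3}\av{\vr|\bu|^3}^{2/3}+2\av{\vr|\bu'|^2}.
\end{align*}
The last term in each line has integral at most $C\ep$ over $Q_T$. By \eqref{cubic} and \eqref{st1}, it follows that $\int_{Q_T}(1-\phi)Y|\bU|^2\le C\ep^{1/3-2\lambda/3}$. Now \eqref{F1} with $f=|\bU|$ and \eqref{sup} give
\[
\|\chi^2\av{\vr}^{1/2}\cE^{1/2}\bU\|^2\le C\ep^{-1/\gamma+1/3-2\lambda/3}=C\ep^{\lambda/3}.\qedhere
\]
\end{proof}

\begin{proof}[\bf Ad Step 3]
Here $J$ is fixed. The function $\cE$ is a quadratic polynomial in $\bV$. By \eqref{rel}, \eqref{Z} and Proposition~\ref{ren}, its coefficients and $Y$ have bounded variation in time with values in $\mathcal{C}(\Omega)$. Apart from the terms with $\cD$, $\mathfrak{m}$ and $\bR$, their time derivatives lie in $L^1(0,T;\mathcal{C}(\Omega))$.

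Let $I(t';t)$ denote $\sum_iI_i$ computed from the solution at time $t'$ and the minimizer at time $t$. Write $\bu=\bU+\bu'$ and $\bu-\bV=\bw+\bu'$ in the flux of \eqref{rel}. By minimality, for $k>0$ and a.a. $t$,
\begin{align*}
\cG(t+k)-\cG(t)&\le(\mathcal{J}_{t+k}-\mathcal{J}_t)(\chi(t),\bV(t))\\
&=\int_t^{t+k}I(t';t)\dd t'+\int_{(t,t+k]\times\Omega}\nabla\av{\phi(t)}\cdot\mathrm{d}\bR\\
&\quad-\int_{(t,t+k]\times\Omega}\Big(\av{\phi(t)}\dd\cD+\av{(1-\phi(t))^2\bar\beta}\dd\mathfrak{m}\Big).
\end{align*}
We have $\cD\ge\frac12\cD^a+\frac12\mathfrak{m}$ and $\frac12\phi+(1-\phi)^2\ge\frac14$. So the measure in the last line dominates $\frac12\av{\phi(t)}\cD^a+\frac14\av{\bar\beta}\mathfrak{m}$. Multiply by $\psi(t)/k$, integrate, and let $k\to0$. The minimizers are bounded in $W^{1,2}(\Omega)$ uniformly in $t$, so continuity of translations in $L^1$ lets us replace $I(t';t)$ by $I(t;t)$.

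It remains to bound the term with $\bR$. For $f\in W^{1,2}(\Omega)$ apply \eqref{F2} to $\av{f^2}^{1/2}$, whose gradient has norm at most $\|\nabla f\|_2$. With \eqref{Phi} we obtain
\[
\int_\Omega|\nabla\av{\phi}|^2f^2\le\int_\Omega|\nabla\phi|^2\av{f^2}\le10\omega^2\|\nabla f\|_2^2+C\ep^{-1-\lambda}\int_\Omega\av{\vr}\av{f^2}.
\]
Since $\|d_\xi f\|^2_{2\gamma/(\gamma-1)}\le C|\xi|^{2-3/\gamma}\|\nabla f\|_2^2$, the last integral is at most $2\int_\Omega\vr f^2+Cr^{2-3/\gamma}\|\nabla f\|_2^2$. Now use \eqref{scales}, \eqref{poin} and $\vr\in\mathcal{C}([0,T];L^{3/2}(\Omega))$. For large $J$ there is $L$ such that, for small $k$ and $|t-t'|\le k$,
\[
\int_\Omega|\nabla\av{\phi(t)}|^2f^2\le16\omega^2\|\nabla f\|_2^2+L\int_\Omega\vr(t')f^2.
\]
By convexity the field $\vec{b}(t'):=\frac1{4\omega k}\int_{t'-k}^{t'}\psi(t)\nabla\av{\phi(t)}\dd t$ satisfies \eqref{adm}. Hence the term with $\bR$ is at most $4\omega C_R$.
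\end{proof}

\begin{proof}[\bf Ad Step 4]
\emph{The term $I_1$.} We have $\fl{e\bU}=\bU\cdot\nabla\cE+((\bU\cdot\nabla)\bV)\cdot\av{\vr(\bu-\bV)}$. The contribution of the second part tends to zero by \eqref{E}. In the first part we integrate by parts and use \eqref{EL}:
\[
-\int_\Omega\phi\,\bU\cdot\nabla\cE=\int_\Omega\phi\,\cE\diver\bU+2\int_\Omega\big(\ep\Delta\chi+(1-\phi)\Phi'Y\big)\bU\cdot\nabla\chi.
\]
Another integration by parts and $\|\nabla\chi\|_4^2\le C\|\chi\|_\infty\|\Delta\chi\|_2$ give $|\int_\Omega\Delta\chi\,\bU\cdot\nabla\chi|\le C\|\nabla\bU\|_2\|\Delta\chi\|_2$. Using \eqref{EL} once more, we get
\[
\int_0^T|I_1|\le C\big(\|\chi\cE\|+\|(1-\phi)Y\|+\|Y\bU\|\|\nabla\chi\|\big)+o(1)\to0.
\]
Here $\|Y\bU\|\le C$ and $\|(1-\phi)Y\|^2\le\ep r^{-2}\int_0^T\cG$.

\emph{The terms $I_2$ and $I_3$.} By \eqref{w}, $\|\nabla(\phi\bw)\|\le C\delta+o(1)$. As $I_2=\int_\Omega\av{\pi^\sharp}\diver(\phi\bw)$ and $\av{\pi^\sharp}\le C\cE$, we have
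\[
\int_0^T|I_2|\le C\|\chi\cE\|\big(\|\nabla\bw\|+\big\||\bw|\nabla\chi\big\|\big)\to0.
\]
Next, $\int_0^T\psi I_3=-\int_{Q_T}\bB:\nabla\vec{\varphi}$ with $\vec{\varphi}:=\psi\,\eta_r*(\phi\bw)$. Jensen's inequality gives $\|\sqrt\vr\vec{\varphi}\|\le C\|\chi\av{\vr}^{1/2}\bw\|$. Since $P^{5/6}=\tau^{-1/2}$, \eqref{low2} and \eqref{w} show that $|\int_0^T\psi I_3|\le C\delta+o(1)$.

\emph{The term $I_4$.} By \eqref{H},
\[
|I_4|\le\frac Cr\int_\Omega\chi^2\big\langle\big(\vr|\bu-\bV|^2+\sqrt{PH}+\pi\one_{\{\pi>4P\}}\big)|\bu'|\big\rangle.
\]
H\"older's inequality gives
\[
\av{\vr|\bu-\bV|^2|\bu'|}\le C\cE^{1/2}\av{\vr^3}^{1/6}(rN+|\bw|)\,rN,
\]
and $\av{\vr^3}\le Cr^{-3}$. By \eqref{E}, the time integral of the first part is at most $C(\ep/r)^{1/2}$. That of the second part is at most $C(P\int_0^T\cG)^{1/2}\|N\|=o(1)$.

For the third part put $\Lambda:=J^2$. By \eqref{tail}, the pairs with $|x-y|>\Lambda r$ contribute at most $Cr^{-1}\exp(-\Lambda/2)=o(1)$. For a cube $K$ of side $r$ and centre $y_K$, let
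\[
B_K:=B_{2\Lambda r}(y_K),\qquad\phi_K:=\int_{B_K}\chi^2(x)\eta_r(x-y_K)\dd x\le1.
\]
By \eqref{SP}, the remaining pairs contribute at most
\begin{equation}\label{near}
\frac{C\Lambda^{1/2}}r\int_0^T\sum_K\phi_K\|\pi\one_{\{\pi>4P\}}\|_{L^{6/5}(K)}\|\nabla\bu\|_{L^2(3B_K)}.
\end{equation}
We apply Proposition~\ref{P2} with $2P$ in place of $P$. By \eqref{H},
\[
m_K\le C\int_{B_K}\chi^2(x)\int_K\eta_r(x-y)H(y)\dd y\dd x.
\]
Thus $\sum_Km_K\le C\cG$, and by \eqref{sup} $m_K\le m_0:=C\Lambda^3\ep r$. For large $J$ we have $m_0\le Pr^3$, and each of the three terms in Proposition~\ref{P2} is at most $C\Lambda^3\ep r$. The balls $3B_K$ overlap at most $C\Lambda^3$ times. So \eqref{near} is at most $C\Lambda^{7/2}(\ep/r)^{1/2}$, which tends to zero by \eqref{scales}.

\emph{The term $I_5$.} The expression $\fl{\bB\bu'}-\av{\bB:\nabla\bu}$ vanishes when $\bB$ does not depend on $y$. We may therefore replace $\bB(y)$ by $\bB(y)-\bB(x)$. With \eqref{H}, \eqref{low1} and \eqref{scales} this gives
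\[
\int_0^T|I_5|\le C\Big(\int\eta_r(\xi)\|d_\xi\bB\|^2\dd\xi\Big)^{1/2}+C\Big(P\int_0^T\cG\Big)^{1/2}\to0.
\]

\emph{The term $I_6$.} We have $|\nabla\bar\beta|\le\bar\beta/s$ and, by Proposition~\ref{ren},
\[
|\partial_t\bar\beta|\le s^{-1}\bar\beta^{1/2}(\eta_s*|\bu|^2)^{1/2}+\eta_s*|\diver\bu|.
\]
Integrating by parts in the term with $\vec{q}$, we find
\begin{align*}
\int_0^T|I_6|\le{}&\int_{Q_T}(1-\phi)^2\big(|\av{F}|+\av{Z}\,\eta_s*|\diver\bu|\big)\\
&+C\|\nabla\chi\|+\frac Cs\Big(\int_0^T\cG\Big)^{1/2}+C\tau.
\end{align*}
The factor multiplying $(1-\phi)^2$ is equi-integrable. So all terms tend to zero by \eqref{st1}.
\end{proof}

\begin{proof}[\bf Ad Step 5]
For large $J$ and $s'\in[s/2,s]$ we have $s'\ge\ep$, and hence $\Theta_{s'}\le C_0\av{\bar\beta}$ with an absolute constant $C_0$. As $J$ varies, these intervals cover all small $s'$. Steps 1, 3 and 4 give
\[
\frac12\int_{Q_T}\psi\cD^a+\frac1{4C_0}\limsup_{s'\to0+}\int\psi\,\Theta_{s'}\dd\mathfrak{m}\le4\omega C_R+C(\omega)\delta.
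\]
The left-hand side depends on neither $\delta$ nor $\omega$, so it vanishes. Since $\mathfrak{m}$ is finite, we may let $\psi\nearrow1$. This proves Theorem~\ref{mech}.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{S3}

Part (b) is proved in Subsections~\ref{S31} and \ref{S32}, and part (a) in the remaining subsections. Throughout, $\bA:=\bS-(\vr\vt+\frac a3\vt^4)\bI$. The bounds \eqref{class} give
\begin{equation}\label{temp}
\vt\in L^\infty L^4\cap L^\alpha L^{3\alpha}\subset L^{\alpha+8/3}(Q_T).
\end{equation}
Hence $\vr\vt$ and $\vt^4$ lie in $L^q(Q_T)$ for some $q>2$, $\bA\in L^2(Q_T)^{3\times3}$, and $\kappa\nabla\vt$ is integrable.

\subsection{Comparison of the defects}\label{S31}

Let $(\vr,\bu,\vt)$ be a suitable weak solution. Test functions depending only on time show that the measures $\nu_h$, $h\in\mathcal{H}$, are finite. Put $\cD:=\nu_1$. Subtracting its definition from \eqref{energyR}, we obtain \eqref{D}. We claim that
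\begin{equation}\label{comp}
0\le\nu_h\le h(0)\cD\quad\text{in }Q_T\qquad\text{for all }h\in\mathcal{H}.
\end{equation}
Equivalently, $\nu_g\ge0$ for the non-negative, non-decreasing function $g:=h(0)-h$.

Let $M>1$ be so large that $g$ is constant on $[M,\infty)$. Choose $k\in\mathcal{H}$ equal to $1$ on $[0,M]$ and to $0$ on $[2M,\infty)$. We regularize $z:=\min\{\vt,2M\}$ in time as Landes \cite{La} does:
\[
\partial_tz_n=n(z-z_n),\qquad z_n(0)=0.
\]
Then $0\le z_n\le2M$ and $z_n\to z$ in $L^2W^{1,2}$. The function $e_k$ and its flux are square integrable and $F_k\in L^1(Q_T)$. So $\nu_k\ge0$ can be tested by $\varphi g(z_n)$, where $0\le\varphi\in\mathcal{C}_c^\infty(Q_T)$.

Write $ge_k-e_{gk}=\vr\Gamma_1+\Gamma_2$, where $\Gamma_1$ and $\Gamma_2=gG_k-G_{gk}$ are functions of the temperature alone. Since $e_k$ and $g$ are non-decreasing in the temperature,
\[
e_k(\vr,\vt)\,\partial_tg(z_n)\ge e_k(\vr,z_n)\,\partial_tg(z_n)=\vr\,\partial_t\Gamma_1(z_n)+\partial_t\Gamma_2(z_n).
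\]
Insert this inequality, use \eqref{mass} tested by $\varphi\Gamma_1(z_n)$, and let $n\to\infty$. We get
\begin{align*}
0\le\int_{Q_T}\Big(&-e_{gk}\partial_t\varphi+\vr\bu\cdot\nabla(\varphi\Gamma_1(\vt))\\
&-\big(e_k\bu-k(\vt)\kappa\nabla\vt\big)\cdot\nabla(\varphi g(\vt))+F_k\,g(\vt)\varphi\Big).
\end{align*}
After adding $0=\int_{Q_T}\diver(\varphi\Gamma_2(\vt)\bu)$, the right-hand side is exactly $\nu_{gk}$ applied to $\varphi$.

Now let $M\to\infty$. We have $(gk)'\le g'$, and all terms of $\nu_{gk}$ other than $(gk)'\kappa|\nabla\vt|^2$ converge by dominated convergence. Hence $\nu_g\ge0$, which is \eqref{comp}.

\subsection{Identification of the entropy defect}\label{S32}

We first consider the initial time. The functions $\vr$ and $\vr\bu$ are weakly continuous in time, and $E_{\rm m}$ is convex in them. By conservation of energy,
\[
\cD(\{0\}\times\Omega)=\int_\Omega E_{\rm m}(0)-\operatorname*{ess\,lim}_{t\to0+}\int_\Omega E_{\rm m}(t)\le0.
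\]
So $e_1(t)\to e_1(0)$ weakly in measures as $t\to0+$ outside a null set. For $h\in\mathcal{H}$ and continuous $\bar\vt=\bar\vt(x)>0$, monotonicity of $h$ gives
\[
e_h(\vr,\vt)\le e_h(\vr,\bar\vt)+h(\bar\vt)\big(e_1(\vr,\vt)-e_1(\vr,\bar\vt)\big).
\]
Integrate over $\Omega$, let $t\to0+$, and then let $\bar\vt\to\vt_0$ in $L^4(\Omega)$. It follows that $\nu_h(\{0\}\times\Omega)=0$.

Let $h\in\mathcal{H}$ have compact support and $h(0)=1$. Then $|e_h|\le C_1(1+\vr)$, and \eqref{Z} holds with $\mathfrak{m}:=\nu_h$, $F:=F_h$ and
\[
Z:=(C_1+1)(1+\vr)-e_h,\qquad\vec{q}:=(C_1+1)\vr\bu-e_h\bu+h(\vt)\kappa\nabla\vt.
\]
By \eqref{comp} and Theorem~\ref{mech}, $\nu_h$ is singular and carried by the vacuum. By linearity this holds for every compactly supported $h\in\mathcal{H}$.

Finally, take $0\le\xi_n\in\mathcal{C}_c^\infty(0,\infty)$ with $\xi_n\nearrow1$, and put $h_n(z):=\int_z^\infty\xi_n(y)y^{-2}\dd y$. Then $h_{n+1}-h_n\in\mathcal{H}$, so the measures $\nu_{h_n}$ increase. They converge to $\nu$ in distributions, by dominated convergence and the renormalized equation for $\vr\ln\vr$. The measure $\nu$ is finite because $\Sigma\in L^\infty L^1$. Hence $\nu_{h_n}\to\nu$ in total variation. Since $0\le\Theta_s\le1$, all the properties above pass to $\nu$. This proves (b).

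\subsection{Approximation and a priori estimates}

We use the Galerkin and artificial viscosity scheme of \cite{Fe,FN}, with a friction term added. Fix $m>\max\{5,\gamma+1,1/\lambda\}$. The letters $\ep,\delta\in(0,1)$ now denote the parameters of the scheme. With $\vec{j}:=\vr\bu-\ep\nabla\vr$ and $\vec{f}:=-\delta|\bu|^{m-2}\bu$, consider
\begin{align}
\partial_t\vr+\diver\vec{j}&=0,\label{a1}\\
\partial_t(\vr\bu)+\diver(\bu\otimes\vec{j})+\nabla\pi&=\diver\bA+\vec{f},\label{a2}\\
\partial_t(c_v\vr\vt+a\vt^4)+\diver(c_v\vt\vec{j}+a\vt^4\bu-\kappa\nabla\vt)&=Q,\label{a3}
\end{align}
where $Q:=\bA:\nabla\bu+\ep\gamma\vr^{\gamma-2}|\nabla\vr|^2-\vec{f}\cdot\bu$. The initial data are smooth, with positive density and temperature. They are chosen so that, as $\delta\to0$, the functions $\vr_0$, $\sqrt{\vr_0}\bu_0$, $\vt_0$ are approximated in $L^\gamma$, $L^2$, $L^4$, and the initial entropy stays bounded.

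We project \eqref{a2} onto trigonometric polynomials of degree at most $n$. For a given velocity of this kind, \eqref{a1} and \eqref{a3} have strong solutions that are bounded above and away from zero by the maximum principle. The fixed point argument of \cite[Sect.~3.4]{FN} gives a local solution. It is global because $\int_\Omega E$ is conserved.

Dividing \eqref{a3} by $\vt$ and using \eqref{a1}, we obtain
\[
\frac{\mathrm{d}}{\mathrm{d}t}\int_\Omega\Sigma\ge\int_\Omega\Big(\frac{\bS:\nabla\bu}\vt+\kappa|\nabla\ln\vt|^2+\ep\frac{|\nabla\vr|^2}\vr\Big).
\]
With \eqref{poin}, this gives the bounds on $\vt$ in \eqref{class} and \eqref{temp}. Then $\frac{\mathrm{d}}{\mathrm{d}t}\int_\Omega E_{\rm m}=-\int_\Omega Q$ and Korn's inequality give the bound on $\bu$, together with
\begin{equation}\label{ap}
\ep\|\nabla\vr\|^2+\int_{Q_T}\big(\delta|\bu|^m+|Q|\big)\le C.
\end{equation}
All these bounds are uniform in $n,\ep,\delta$. Multiplying \eqref{a3} by $h(\vt)$, $h\in\mathcal{H}$, gives $\nu_h\ge0$, with $\vr\bu$ replaced by $\vec{j}$ in the flux.

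\subsection{Compactness of the temperature and the density}\label{S34}

We let $n\to\infty$, $\ep\to0$ and $\delta\to0$, in this order. The arguments of this subsection are those of \cite{Li,FN} and serve in all three limits. The sequence is indexed by $k$, and a bar denotes a weak limit along a subsequence. The force $\vec{f}_k$ is used only through $\|\vec{f}_k\|_{L^{m'}(Q_T)}\le C\delta^{1/m}$; its limit need not be identified.

The densities converge in $\mathcal{C}_{weak}([0,T];L^\gamma(\Omega))$, and so
\begin{equation}\label{unif}
\sup_t\Big|\int_\Omega(\vr_k-\vr)f^2\Big|\le o(1)\|f\|_{1,2}^2.
\end{equation}
By the Aubin--Lions lemma, $\vr_k$, $\nabla\cK\vr_k$, $\vr_k\bu_k$ and $c_v\vr_k\vt_k+a\vt_k^4$ are precompact in $L^2(0,T;W^{1,l}(\Omega)^*)$ for every $l>\frac65$. Their products with sequences converging weakly in $L^2W^{1,l}$ therefore pass to the limit. This identifies the convective term and, with \eqref{unif}, gives
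\begin{equation}\label{ustrong}
\int_{Q_T}(\vr_k+\vr)|\bu_k-\bu|^2\to0.
\end{equation}
As $\vt_k$ and $\vt_k^2$ are bounded in $L^2W^{1,2}$, it also gives
\[
c_v\vr\big(\overline{\vt^2}-\vt^2\big)+a\big(\overline{\vt^5}-\overline{\vt^4}\,\vt\big)=0.
\]
Both terms are non-negative, so $\vt_k\to\vt$ a.e. for a subsequence.

In the first limit the densities are compact by parabolic regularity. In the other two, test \eqref{a2} by $\varphi\cK\vr_k$ with $\varphi$ smooth. Here $\cK\vr_k\to\cK\vr$ uniformly, and
\[
(\partial_t+\bu_k\cdot\nabla)\cK\vr_k=\mathcal{C}(\bu_k,\vr_k)+\ep\nabla\vr_k.
\]
By Proposition~\ref{comm}, the commutator is bounded in $L^2W^{1,l}$ with $\frac1l=\frac12+\frac1\gamma<\frac56$. The terms with $\ep$ are $O(\sqrt\ep)$ by \eqref{ap}. The choice $\varphi=1$ bounds $\vr_k$ in $L^{\gamma+1}(Q_T)$.

Two integrations by parts show that $\nabla\bu_k:\nabla\cK\vr_k-\vr_k\diver\bu_k$ converges weakly to the same expression formed from $\vr$ and $\bu$. The viscosities are bounded and converge a.e. Comparison with the limit equation tested by $\varphi\cK\vr$ thus yields the effective viscous flux identity
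\[
\big(\tfrac43\mu(\vt)+\zeta(\vt)\big)\big(\overline{\vr\diver\bu}-\vr\diver\bu\big)=\overline{p\vr}-\overline p\,\vr\ge0.
\]
The sign comes from the monotonicity of $p$ in $\vr$. The equations for $\vr_k\ln\vr_k$ and $\vr\ln\vr$ now give $\int_\Omega(\overline{\vr\ln\vr}-\vr\ln\vr)(t)\le0$. Hence $\vr_k\to\vr$ a.e. for a subsequence.

These convergences preserve the equations for mass and momentum, the bounds \eqref{class} and the conservation of $\int_\Omega E$. They also preserve $\nu_h\ge0$, because the integral of $h(\vt)\bS:\nabla\bu-h'(\vt)\kappa|\nabla\vt|^2$ against a non-negative test function is weakly lower semicontinuous.

\subsection{The local balance of total energy}

\emph{The limit $n\to\infty$.} The velocity is bounded in $L^m(Q_T)$ with $m>5$. Parabolic regularity for \eqref{a1} bounds $\vr$ in $L^\infty(Q_T)$, $\nabla\vr$ in $L^m(Q_T)$, and $\partial_t\vr$, $\nabla^2\vr$ in $L^2(Q_T)$. So $\nabla\vr_k$ converges strongly in $L^2(Q_T)$, and all fluxes in the limit of \eqref{a2} are square integrable.

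We may test that equation by $\varphi\bu$ after mollification in time. The commutator vanishes by Friedrichs' lemma, since $\partial_t\vr\in L^2(Q_T)$ and $\bu\in L^4(Q_T)^3$. With $\Pi:=\frac\pi{\gamma-1}$ we obtain, in $Q_T$,
\begin{equation}\label{mechep}
\partial_tE_{\rm m}+\diver\big(\tfrac12|\bu|^2\vec{j}+(\Pi+\pi)\bu-\bA\bu-\ep\nabla\Pi\big)=-Q,
\end{equation}
where $Q$ is formed from the limit functions and the weak limit $\vec{f}$.

The limit of \eqref{a3} holds with a measure $\overline Q$ on the right. Convexity and the monotonicity of the friction give $\overline Q\ge Q$. By conservation of $\int_\Omega E$, the mass of $\overline Q-Q$ on $[0,T)\times\Omega$ equals $\int_\Omega E_{\rm m}(0)-\int_\Omega E_{\rm m}(0+)$. By convexity, $E_{\rm m}(0+)\ge E_{\rm m}(0)$ as measures. Hence $\overline Q=Q$ and $E_{\rm m}(0+)=E_{\rm m}(0)$. The sum of \eqref{mechep} and \eqref{a3} is \eqref{energy}, including the initial condition, with the additional flux
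\[
-\ep\big(\tfrac12|\bu|^2+c_v\vt\big)\nabla\vr-\ep\nabla\Pi.
\]

\emph{The limits $\ep\to0$ and $\delta\to0$.} As $\ep\to0$ the additional flux tends to zero in distributions, by \eqref{ap}. In both limits, $\vr_k|\bu_k|^2\bu_k$ converges in $L^1(Q_T)$ by \eqref{ustrong} and \eqref{cubic}, and the thermal fluxes converge by \eqref{temp}.

The flux $\pi_k\bu_k$ converges as $\ep\to0$ because $\vr_k$ is bounded in $L^{\gamma+1}(Q_T)$ and $m>\gamma+1$. As $\delta\to0$ we use \eqref{tail} with $\sigma=1/m$. Together with a.e. convergence it gives $\pi_k\to\pi$ in $L^2L^{6/5}$, while $\bu_k\rightharpoonup\bu$ in $L^2L^6$.

Thus \eqref{energyR} holds after each of these limits, with
\[
\bR:=\lim_k\big(\bR_k-\bS_k(\bu_k-\bu)\big)\quad\text{weakly$^*$ in measures},
\]
where $\bR_k=\vec{0}$ in the limit $\ep\to0$. Let $\vec{b}$ be admissible for $\vr$. By \eqref{adm} and \eqref{ustrong},
\[
\limsup_k\Big|\int_{Q_T}\vec{b}\cdot\bS_k(\bu_k-\bu)\Big|\le\sup_k\|\bS_k\|\,\|\nabla(\bu_k-\bu)\|\le C,
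\]
with $C$ independent of $\vec{b}$ and $\delta$. So the limit $\ep\to0$ produces vacuum fluxes with a uniform constant. In the limit $\delta\to0$, \eqref{unif} and \eqref{poin} show that $\frac12\vec{b}$ is admissible for $\vr_k$ when $k$ is large. Hence the final $\bR$ is a vacuum flux as well. This proves (a) and completes the proof of Theorem~\ref{main}.\qed

\section{Consequences and limitations}\label{S4}

\begin{cor}
Let $(\vr,\bu,\vt)$ be a suitable weak solution.
\begin{itemize}
\item[\rm(i)] The measures $\nu$ and $|\bR|$ vanish on the set $\{\liminf_{s\to0+}\Theta_s>0\}$. This set contains every $(t,x)$ such that $\{\vr(t)>c\}$ has positive lower density at $x$ for some $c>0$.
\item[\rm(ii)] Let $I\subset(0,T)$ and $B\subset\Omega$ be open, and let $1/\vr\in L^\infty(I;L^q(B))$ for some $q>3/\lambda$. Then \eqref{energy} and the entropy equality
\[
\partial_t\Sigma+\diver(\Sigma\bu-\kappa\nabla\ln\vt)=\frac{\bS:\nabla\bu}\vt+\kappa|\nabla\ln\vt|^2
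\]
hold in the sense of distributions in $I\times B$.
\end{itemize}
\end{cor}

\begin{proof}
Part (i) follows from \eqref{vac} and Fatou's lemma. In (ii), the bound on $1/\vr(t)$ holds for every $t\in I$, by continuity of $\vr$ in time and Fatou's lemma. Chebyshev's inequality gives $1-\Theta_s\le Cs^{\lambda q-3}\to0$ locally uniformly in $I\times B$, so (i) applies.
\end{proof}

We have not shown that $\nu$ and $\bR$ vanish inside the vacuum, nor that a vacuum cannot form from positive initial densities. The proof is for periodic flows with bounded viscosities. It uses $\gamma>3$ in Proposition~\ref{P1} and in \eqref{scales}, so it does not cover the exponent $\gamma=\frac53$ treated in \cite{FN}.

\begin{thebibliography}{99}
\bibitem{ABK} A. Abbatiello, M. Bul\'i\v{c}ek, P. Kaplick\'y, On solutions for a generalized Navier--Stokes--Fourier system fulfilling the entropy equality, Philos. Trans. Roy. Soc. A 380 (2022); arXiv:2201.07024.
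\bibitem{AT} L. Ambrosio, V. M. Tortorelli, Approximation of functionals depending on jumps by elliptic functionals via $\Gamma$-convergence, Comm. Pure Appl. Math. 43 (1990), 999--1036.
\bibitem{BJ} D. Bresch, P.-E. Jabin, Global existence of weak solutions for compressible Navier--Stokes equations: thermodynamically unstable pressure and anisotropic viscous stress tensor, Ann. of Math. 188 (2018), 577--684.
\bibitem{BFM} M. Bul\'i\v{c}ek, E. Feireisl, J. M\'alek, A Navier--Stokes--Fourier system for incompressible fluids with temperature dependent material coefficients, Nonlinear Anal. Real World Appl. 10 (2009), 992--1015.
\bibitem{BKW} M. Bul\'i\v{c}ek, P. Kaplick\'y, L. Wintrov\'a, On the continuity in time of solutions to a generalized Navier--Stokes--Fourier system, arXiv:2510.21218.
\bibitem{CM} R. R. Coifman, Y. Meyer, On commutators of singular integrals and bilinear singular integrals, Trans. Amer. Math. Soc. 212 (1975), 315--331.
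\bibitem{DMOP} G. Dal Maso, F. Murat, L. Orsina, A. Prignet, Renormalized solutions of elliptic equations with general measure data, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 28 (1999), 741--808.
\bibitem{DL} R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989), 511--547.
\bibitem{DR} J. Duchon, R. Robert, Inertial energy dissipation for weak solutions of incompressible Euler and Navier--Stokes equations, Nonlinearity 13 (2000), 249--255.
\bibitem{Fe} E. Feireisl, Dynamics of Viscous Compressible Fluids, Oxford University Press, 2004.
\bibitem{FLSY} E. Feireisl, M. Luk\'a\v{c}ov\'a-Medvid'ov\'a, B. She, Y. Yuan, Convergence of a finite volume method to weak solutions for the compressible Navier--Stokes--Fourier system, arXiv:2603.20758.
\bibitem{FN} E. Feireisl, A. Novotn\'y, Singular Limits in Thermodynamics of Viscous Fluids, 2nd ed., Birkh\"auser, 2017.
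\bibitem{FNP} E. Feireisl, A. Novotn\'y, H. Petzeltov\'a, On a class of physically admissible variational solutions to the Navier--Stokes--Fourier system, Z. Anal. Anwend. 24 (2005), 75--101.
\bibitem{La} R. Landes, On the existence of weak solutions for quasilinear parabolic initial-boundary value problems, Proc. Roy. Soc. Edinburgh Sect. A 89 (1981), 217--237.
\bibitem{Li} P.-L. Lions, Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models, Oxford University Press, 1998.
\bibitem{NS} A. Novotn\'y, I. Stra\v{s}kraba, Introduction to the Mathematical Theory of Compressible Flow, Oxford University Press, 2004.
\end{thebibliography}
\end{document}
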